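\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{sett}[thm]{Setup}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\bc}{\mathbf c}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Act}{\mathrm{Act}}
\newcommand{\Link}{\mathrm{Link}}
\newcommand{\Mem}{\mathrm{Mem}}
\newcommand{\Alarm}{\mathrm{Alarm}}
\newcommand{\step}[1]{\par\smallskip\noindent{\bf [#1]}\ }

\title[The optimal bound in the induced removal lemma]{The Optimal Bound in the Removal Lemma for Finitely and Infinitely Many Forbidden Hypergraphs}
\author{Claude}
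\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Ishigami proved a removal lemma for infinite families of forbidden partite $k$-uniform hypergraphs and raised the problem of improving its bound. We bound its constants by the $k$-th Ackermann function, built on the coloring number of the family and evaluated at $O(1/\eps)$. We show that this is optimal already for a finite family. The same holds without vertex partitions: the worst-case bound in the induced removal lemma for finite families of $k$-uniform hypergraphs is $A_k(\Theta(1/\eps))$. In particular, there is a graph whose induced removal lemma requires a tower of height $\Theta(1/\eps)$. For non-induced hypergraph removal we obtain the bound $A_k(O(\log(1/\eps)))$.
\end{abstract}
\maketitle

\section{Introduction}

Removal lemmas go back to Ruzsa and Szemer\'edi \cite{RuSz}. The version for $k$-uniform hypergraphs ($k$-graphs) is due to Gowers \cite{G} and to Nagle, R\"odl, Schacht and Skokan \cite{NRS,RSk}. Induced copies in graphs were treated by Alon, Fischer, Krivelevich and Szegedy \cite{AFKS}, and infinite families by Alon and Shapira \cite{AS05,AS08}. Ishigami \cite{I} proved the lemma for infinite families of partite $k$-graphs. R\"odl and Schacht \cite{RS} and Austin and Tao \cite{AT} proved it without a vertex partition, by arguments that give no explicit bound. Ishigami's proof is effective in terms of a coloring number of the family, and he proposed improving the resulting bound.

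Write $f^{\circ n}$ for the $n$-th iterate of $f$. For an increasing function $E:\mathbb N\to\mathbb N$ with $E(x)\ge2^x$, put
\[
A_1^E=E,\qquad A^E_{j+1}(x)=(A_j^E)^{\circ x}(1).
\]
We omit $E$ when $E(x)=2^x$, so that $A_2$ is the tower function. Real arguments are rounded.

Hypergraph regularity gives bounds no better than $A_k(\eps^{-O(1)})$ for non-induced removal, and regular partitions do require the $k$-th level \cite{MS}. For graphs, Fox \cite{Fox} obtained $A_2(O(\log(1/\eps)))$ for non-induced removal, and Conlon and Fox \cite{CF} obtained $A_2(\eps^{-O(1)})$ for induced removal. To our knowledge, the lower bounds known for a fixed finite family of unordered graphs or hypergraphs are only quasi-polynomial; see \cite{RuSz,AS06,GS}. For ordered matrices, a recent preprint of OpenAI \cite{OAI} gives $\exp(\Omega(\eps^{-1/2}))$.

Our first result is the following form of Ishigami's theorem. The coloring number $\Psi_\cF$ and the density of a copy are defined in Section~\ref{s:statement}.

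\begin{thm}\label{t:partite}
Let $r\ge k\ge2$, let $\cF$ be any family of $r$-partite $k$-graphs, and let $E(x)\ge\max\{2^x,\Psi_\cF(x)\}$ be increasing. For $0<\eps\le1/2$ put $N=A_k^E(C/\eps)$, where $C=C(r,k)$. Every $r$-partite $k$-graph $G$ with $n$ vertices in each part satisfies one of the following.
\begin{enumerate}
\item[(i)] Changing at most $\eps\binom rk n^k$ edges makes $G$ induced $\cF$-free.
\item[(ii)] Some $F\in\cF$ with at most $N$ vertices in each part has induced density at least $1/N$ in $G$.
\end{enumerate}
\end{thm}

If $\Psi_\cF$ is at most a tower of bounded height, and in particular if $\cF$ is finite, then $N\le A_k(O(1/\eps))$. Theorem~\ref{t:sharp} shows that this is optimal up to the implied constant. Both bounds carry over to $k$-graphs with no vertex partition. Call an $n$-vertex $k$-graph \emph{$\eps$-far} from a property if it cannot be given the property by changing at most $\eps n^k$ edges. For a finite family $\cF$, let $\mathrm{Rem}_\cF(\eps)$ be the least $N$ such that every $n$-vertex $k$-graph that is $\eps$-far from being induced $\cF$-free has at least $n^{v(F)}/N$ induced copies of some $F\in\cF$.

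\begin{thm}\label{t:ordinary}
Let $k\ge2$.
\begin{enumerate}
\item[(a)] Every finite family $\cF$ of $k$-graphs satisfies $\mathrm{Rem}_\cF(\eps)\le A_k(C_\cF/\eps)$ for $0<\eps\le 1/2$.
\item[(b)] There are a finite family $\cF_k$ of $k$-graphs and $c>0$ such that $\mathrm{Rem}_{\cF_k}(\eps)\ge A_k(c/\eps)$ for all small $\eps$. The family $\cF_2$ consists of a single graph.
\end{enumerate}
\end{thm}

Thus the tower in \cite{CF} is necessary, and its correct height is $\Theta(1/\eps)$. No primitive recursive function bounds the induced removal lemma in all uniformities. Our upper bound is sensitive to the entropy of $G$, and so it also extends Fox's theorem to hypergraphs.

\begin{cor}\label{c:fox}
Let $F$ be a $k$-graph and $0<\eps\le1/2$. Every $n$-vertex $k$-graph that is $\eps$-far from having no copy of $F$, induced or not, has at least $n^{v(F)}/A_k(C_F\log(1/\eps))$ copies of $F$.
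\end{cor}

We prove no lower bound for non-induced removal, and for $k\ge3$ we do not reduce $\cF_k$ to a single $k$-graph.

The upper bound uses random representatives, as in \cite{AFKS,AS05,I,CF}, and entropy, as in \cite{Fox}. The representatives are drawn from a partition that is only weakly regular. The lower bound starts from an idea of \cite{OAI}: forbidden induced patterns can propagate a forced value into a very sparse set of entries. The use of anchor vertices to assign roles also appears there. We make each such propagation supply the addresses for an exponentially longer one, and protect it with expander codes \cite{Tan,SS} and self-correction \cite{BLR}. This passage from one scale to the next is in the spirit of robust tilings \cite{DRS}.

\section{Testability}

A property of $k$-graphs is \emph{hereditary} if it is closed under taking induced subgraphs. A \emph{completion} of an $r$-partite $k$-graph is a $k$-graph on the same vertices that agrees with it on all \emph{crossing} $k$-sets, those with at most one vertex in each part. Completions reduce the theorem of R\"odl and Schacht \cite{RS} to the partite case and make it quantitative.

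\begin{cor}\label{c:test}
Let $\cP$ be a hereditary property of $k$-graphs and $r=\max\{k,\lceil1/\eps\rceil\}$. Let $\cF$ consist of the $r$-partite $k$-graphs with no completion in $\cP$. Let $N$ be the bound of Theorem~\ref{t:main} for $\cF$, $b=2$ and $\eps/4$, with $H(G)$ replaced by $1$. Then $\cP$ can be tested with one-sided error from a sample of $N^{O(1)}$ vertices.
\end{cor}

\begin{proof}
The tester accepts if the sample spans a member of $\cP$, so it accepts every member of $\cP$. If the input $G$ has $n<2r^2N^3$ vertices, it reads all of $G$. Suppose that $n$ is larger and $G$ is $\eps$-far from $\cP$. Split the vertices into $r$ nearly equal parts, and apply Theorem~\ref{t:main} to the crossing $k$-sets.

In case (i) the modified partite graph is not itself in $\cF$, so it has a completion in $\cP$. This changes at most $\eps n^k/2$ crossing sets and $n^k/(2r)$ other sets, a contradiction.

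So (ii) holds for some $F$. A random map of $V(F)$ into the respective parts fails to be injective with probability at most $r^2N^2/n\le1/(2N)$. Hence
\begin{equation}\label{e:test}
\Prob[\text{the map is injective and its image spans a $k$-graph outside }\cP]\ge\frac1{2N}.
\end{equation}
Since $r\le N$, a sample of $N^{O(1)}$ vertices supplies $10N$ independent such maps with high probability.
\end{proof}

Conversely, the examples for Theorem~\ref{t:ordinary}(b) need a sample of $A_k(\Omega(1/\eps))$ vertices before a member of $\cF_k$ appears with probability $1/2$.

\section{Statement of the Main Theorems}\label{s:statement}

\begin{sett}
Fix finite probability spaces $\Omega_1,\dots,\Omega_r$. For $I\subset[r]$ with $1\le|I|\le k$, the elements of $\Omega_I=\prod_{i\in I}\Omega_i$ are \emph{faces}, and they are \emph{edges} if $|I|=k$. The \emph{facets} of a face are its restrictions to one vertex fewer. A \emph{$b$-colored graph} $G$ gives each edge a color in $[b]$. With $I$ uniform among the $k$-subsets of $[r]$ and $e\in\Omega_I$ random, put
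\[
\mathrm{dist}(G,G')=\Prob[G(e)\ne G'(e)],\qquad H(G)=H(G(e)\mid I)\le\log b .
\]
Here $H$ is Shannon entropy, with natural logarithms.

A \emph{forbidden graph} $F$ has $r$ finite vertex sets, and each of its edges either has a color in $[b]$ or is \emph{invisible}. It is \emph{$h$-vertex} if each vertex set has at most $h$ elements. Its \emph{density} in $G$ is the probability that $G(\phi(e))=F(e)$ for all visible $e$, where $\phi$ maps the vertices of $F$ independently into the respective spaces $\Omega_i$.
\end{sett}

\begin{df}[Templates and the coloring number]
A \emph{template} $T$ of size at most $M$ consists of nonempty sets $C_J$ with $|C_J|\le M$ for $1\le|J|<k$, and, for $|I|=k$, maps $g_I$ from $\prod_{\emptyset\ne J\subsetneq I}C_J$ to nonempty sets of edge colors. It \emph{colors} $F$ if the faces of $F$ with fewer than $k$ vertices can be given colors from the sets $C_J$ so that each visible edge $e$ has $F(e)\in g_I(\text{colors of the proper faces of }e)$.

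The \emph{coloring number} $\Psi_\cF(M)$ is the least $h\ge1$ such that every template of size at most $M$ that colors a member of $\cF$ colors an $h$-vertex member. It is finite because there are finitely many such templates. This is the function $h^\circ$ of \cite{I}, with equal arguments.
\end{df}

\begin{thm}[Main Theorem]\label{t:main}
For each $k\ge2$ there is $C$ with the following property. Let $r\ge k$, $b\ge2$ and $0<\eps\le1/2$. Let $\cF$ be a family of forbidden graphs. Let $E$ be increasing, with $E(x)\ge2^x$ for all $x$ and $E(x)\ge\Psi_\cF(x)$ for $x\ge r$. For a $b$-colored graph $G$ put
\[
N=\bigl(A^E_{k-1}\bigr)^{\circ\lceil C(1+H(G)/\eps)\rceil}\bigl(\lceil rb/\eps\rceil\bigr).
\]
Then one of the following holds.
\begin{enumerate}
\item[(i)] There is $G'$ with $\mathrm{dist}(G,G')\le\eps$ in which every $F\in\cF$ has density $0$.
\item[(ii)] Some $N$-vertex $F\in\cF$ has density at least $1/N$ in $G$.
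\end{enumerate}
\end{thm}

To bound the change in each $\Omega_I$ separately, as in \cite{I}, replace $\eps$ by $\eps/\binom rk$.

\begin{thm}[Sharpness]\label{t:sharp}
For each $k\ge2$ there are $r$, $c>0$ and a finite family of $1$-vertex $2$-colored forbidden graphs such that, for all small $\eps$, some $G$ violates {\rm(i)} although every member of the family has density at most $1/A_k(c/\eps)$ in $G$.
\end{thm}

We shall use two elementary estimates. The second follows by induction on $j$, with $C'$ depending on $C$ and $j$:
\begin{equation}\label{e:ack}
(A_j^E)^{\circ n}(x)\le A^E_{j+1}(n+\log^*x),\qquad
E\le A_1^{\circ C}\ \Longrightarrow\ A_j^E\le A_j^{\circ C'}.
\end{equation}

\section{Definition of Stability and Two Regularity Lemmas}

\begin{df}[Stability]
A \emph{complex} $\bc$ consists of colorings $\bc_I:\Omega_I\to C_I$ for $1\le|I|\le k$. Its \emph{size} is $\max|C_I|$. The \emph{total color} $\bc\langle e\rangle$ of a face lists the colors of all its nonempty subfaces, and the \emph{frame} $\partial\bc(e)$ lists those of the proper ones.

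Let $c_0=c_0(k)>0$ be a small constant, fixed in Lemma~\ref{l:main}. Put $\eps_k=c_0\eps$, and $\eps_j=(c_0\eps)^2$ for $j<k$. Level $j$ of $\bc$ is \emph{$(\eps,L)$-stable} if, for every refinement $\bc'$ of the colorings $\bc_J$ with $|J|<j$ into at most $L$ colors each, the average over $|I|=j$ of
\[
H(\bc_I(e)\mid\partial\bc(e))-H(\bc_I(e)\mid\partial\bc'(e))
\]
is at most $\eps_j$. The complex is $(\eps,L)$-stable if levels $2,\dots,k$ are.
\end{df}

\begin{lemma}[Stability]\label{l:stable}
Let $f=E^{\circ C_1}$. Every $b$-colored $G$ is the edge coloring of an $(\eps,f(M))$-stable complex of size at most $M$, where
\[
rb/\eps\le M\le\bigl(A^E_{k-1}\bigr)^{\circ\lceil C(1+H(G)/\eps)\rceil}\bigl(\lceil rb/\eps\rceil\bigr)
\]
and $C=C(k,C_1)$.
\end{lemma}

\begin{proof}
Start with $G$ on the edges and constant colorings elsewhere. At any time, let $M$ be the larger of the current size and $\lceil rb/\eps\rceil$. We define procedures $S_j$ that refine only levels below $j$ and end with levels $2,\dots,j$ being $(\eps,f(M))$-stable. Procedure $S_1$ does nothing. Procedure $S_j$ runs $S_{j-1}$ and stops if level $j$ is stable. Otherwise it passes to a refinement witnessing the instability and starts a new round.

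Each new round lowers the average of $H(\bc_I\mid\partial\bc)$ over $|I|=j$ by more than $\eps_j$, and no step raises it. So $S_j$ has $O_k(M^3)$ rounds if $j<k$, where $M$ is the initial value, and $S_k$ has at most $1+H(G)/(c_0\eps)$ rounds. By induction on $j$, one round of $S_j$ replaces $M$ by at most $(A^E_{j-1})^{\circ O(1)}(M)$. Indeed, for $j<k$ the whole of $S_j$ then replaces $M$ by at most $A_j^E(O(M^3))\le(A_j^E)^{\circ O(1)}(M)$. Running $S_k$ proves the lemma.
\end{proof}

The next lemma is an iterated form of Frieze--Kannan regularity \cite{FK}. Let $\mathcal K_h$ be the set of faces on $r$ vertex sets of size $h$. Given colorings $y_I$ of all faces, let $K_I$ be the conditional law of $y_I(e)$ given the $y$-colors of the facets of $e$. For $|I|=1$ it is the law of $y_I$, and on null conditions it is arbitrary. The \emph{model coloring} colors $\mathcal K_h$ in order of size, each face independently according to $K_I$ given its facets.

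\begin{lemma}[Weak regularity and counting]\label{l:weak}
Let $\bc$ have size at most $M\ge r$, let $G^+$ color the edges with at most $M$ colors, and let $\zeta>0$. There are colorings $y_I$ with at most $A_1^{\circ O_k(1)}(M+h+1/\zeta)$ colors such that $y=G^+$ on the edges, $y(e)$ determines $\bc\langle e\rangle$ on all other faces, and the following holds. For each $j\le k$, the model coloring of the $j$-vertex faces of $\mathcal K_h$ is within total variation distance $\zeta$ of their coloring $y\circ\phi$, where $\phi$ is a random map.
\end{lemma}

\begin{proof}
Let $n=|\mathcal K_h|$. Suppose that level $j\ge2$ is defined and has at most $B$ colors. Put $\eta=\zeta/(knB^n)$, and start level $j-1$ from the total colors of $\bc$. Suppose that, for some $|I|=j$ and some color $\beta$, the function $1[y_I=\beta]-K_I(\beta\mid\cdot)$ has correlation above $\eta$ in absolute value with a product of indicators of sets in the $j$ facet spaces. Refine level $j-1$ by these sets. This raises $\sum_{I,\beta}\|K_I(\beta\mid\cdot)\|_2^2\le r^k$ by at least $\eta^2$. The process therefore stops with at most $M^{2^k}2^{r^k/\eta^2}$ colors. Descending through the levels gives the size bound.

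Fix a coloring $(\beta_e)$ of the $j$-vertex faces of $\mathcal K_h$. In $\Ex\prod_e1[y(\phi(e))=\beta_e]$, replace the factors one at a time by the corresponding values of $K_I$. Once the vertices outside $e$ are fixed, every other factor is a $[0,1]$-valued function of a facet of $e$. So each replacement costs at most $\eta$. Summing over the at most $B^n$ colorings, the true level $j$ is within $\zeta/k$ of the result of applying the kernels to the true level $j-1$. Level $1$ is exact, and induction on $j$ finishes the proof.
\end{proof}

\section{Lemmas for the Upper Bound and Their Proofs}

\begin{lemma}[Main Lemma]\label{l:main}
There is $C=C(k)$ such that the following holds. Let $M\ge\max\{r,1/\eps\}$ and $L=A_1^{\circ C}(M+h)$. Let $\bc$ be an $(\eps,L)$-stable complex of size at most $M$. Let $G^+$ refine its edge coloring and have at most $M$ colors. Then there is a template $T$, with the sets $C_J$ of $\bc$ and the edge colors of $G^+$, such that:
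\begin{enumerate}
\item[(a)] for random $I$ and $e\in\Omega_I$, with probability at least $1-\eps$ some color in $g_I(\partial\bc(e))$ refines $\bc_I(e)$;
\item[(b)] every $h$-vertex graph colored by $T$ has density at least $1/L$ in $G^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put
\[
n=|\mathcal K_h|,\quad \alpha=c_0\eps/M^2,\quad \rho=\tfrac14(M+1)^{-n},\quad \zeta=\tfrac12\alpha^n(\alpha^n\rho)^{2^n},
\]
and apply Lemma~\ref{l:weak}. For large $C$, both $1/\zeta$ and the number of $y$-colors are at most $L$. Let $K_J^\bc$ be the law that $K_J$ induces on $C_J$, and let $p_J$ be the conditional law of $\bc_J$ given the frame. Let $\Delta_J$ be the expected Kullback--Leibler divergence of $K_J^\bc$ from $p_J$ at a random face. It equals the entropy lost by conditioning on the $y$-colors of the facets instead of the frame. So its average over $|J|=j$ is at most $\eps_j$.

\step{Representatives} For $|J|<k$ and each $a\in\prod_{\emptyset\ne J'\subset J}C_{J'}$ we choose a $y$-color $\theta(a)$, in order of $|J|$ and conditionally independently. Feed $K_J$ with the values of $\theta$ on the restrictions of $a$ to the facets. Draw $\theta(a)$ from this law conditioned on having $\bc$-color $a_J$, if that event has probability at least $\alpha$. Otherwise draw it without conditioning. For $|I|=k$ put
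\[
g_I(a)=\{\beta: K_I(\beta\mid\theta\text{ on the facets of }a)\ge\alpha\}.
\]
This set is nonempty since $\alpha\le1/M$.

\step{Proof of (a)} Fix $I$. Consider four laws for a family $(a_J,y_J)_{\emptyset\ne J\subsetneq I}$.
\begin{enumerate}
\item[$P_0$:] $a$ and $y$ are the colors of the faces of a random edge $e$.
\item[$P_1$:] $y$ is the model coloring, and $a_J$ is the $\bc$-color recorded by $y_J$.
\item[$P_2$:] the $a_J$ are drawn successively from the kernels $p_J$, and $y_J=\theta(a|_J)$.
\item[$P_3$:] $a=\partial\bc(e)$ for a random edge $e$, and $y_J=\theta(a|_J)$.
\end{enumerate}
Under $P_1$, outside an event of probability $O_k(\zeta)$, no kernel meets a null condition, and then the $\bc$-colors recorded by different faces agree. So $P_0$ and $P_1$ are within $O_k(\zeta)$ on the pair formed by $a$ and the $y$-colors of the facets of $I$.

Couple $P_1$ and $P_2$ face by face. Given a common past, they separate at $J$ with probability at most $\|K_J^\bc-p_J\|_{\rm TV}+M\alpha$. By Lemma~\ref{l:weak} and Pinsker's inequality, they are within
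\[
\tau=\sum_{\emptyset\ne J\subsetneq I}\sqrt{\Delta_J}+O_k(M\alpha+\zeta).
\]
In particular, the laws of $a$ under $P_2$ and $P_3$ are within $O_k(\tau)$. These two laws have the same conditional law of $y$ given $a$. Hence $P_3$ and $P_0$ are within $O_k(\tau)$ on the pair above.

If no color in $g_I(\partial\bc(e))$ refines $\bc_I(e)$, then $K_I^\bc(\bc_I(e)\mid\theta)<M\alpha$. Given the frame and $\theta$, the color $\bc_I(e)$ has law $p_I$. A color $\beta$ with $K_I^\bc(\beta)<M\alpha$ satisfies
\[
p_I(\beta)\le4M\alpha+4\bigl(\sqrt{p_I(\beta)}-\sqrt{K_I^\bc(\beta)}\bigr)^2,
\]
and the sum of these squares is at most the divergence. Passing from $P_3$ to $P_0$, the failure probability is at most $4M^2\alpha+4\Delta_I+O_k(\tau)$. Its average over $I$ is $O_k(c_0\eps)$, which is at most $\eps/4$ for small $c_0$. So (a) holds for $\theta$ with probability at least $3/4$.

\step{Proof of (b)} A \emph{pattern} is a graph $F$ on the vertices of $\mathcal K_h$ together with colors from the sets $C_J$ on its smaller faces. There are at most $(M+1)^n$ patterns. Suppose that a pattern is a valid coloring by $T$ with probability at least $\rho$. We claim that $F$ has density at least $\zeta$. A union bound then gives (b) with probability at least $3/4$.

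Group the smaller faces into classes by index and total color, and let class $a$ have $n_a$ faces. On these classes, the law of $\theta$ is at most $\alpha^{-n}$ times the law of the same process without any conditioning. Generate that process from independent uniform variables $u_a\in[0,1]$, one for each class. The set $\Lambda$ of vectors $u$ for which the pattern is valid has measure at least $\alpha^n\rho$.

The model coloring is generated in the same way, but with one variable for each face. By Jensen's inequality, applied in each coordinate, the probability that every choice of one face from each class gives a point of $\Lambda$ is at least $|\Lambda|^{\prod n_a}\ge|\Lambda|^{2^n}$. The proper faces of an edge lie in different classes. So on this event every visible edge receives its $F$-color with conditional probability at least $\alpha$. Thus the model coloring produces $F$ with probability at least $2\zeta$, and Lemma~\ref{l:weak} proves the claim.
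\end{proof}

To handle completions we need a case of the Ne\v set\v ril--R\"odl theorem \cite{NR} with a bound of fixed tower height. An \emph{$M$-colored set} is an ordered set whose nonempty subsets of size at most $k$ have colors in $[M]$. The \emph{type} of a $k$-subset is the $M$-colored set that it induces, up to isomorphism.

\begin{lemma}\label{l:ramsey}
For $\ell\ge k$ and $M\ge2$ there is an $M$-colored set $X$ of size at most $A_1^{\circ O_{k,\ell}(1)}(M)$ with the following property. For every $\chi:\binom Xk\to\{0,1\}$ there is a function $\hat\chi$ on types such that every $M$-colored set of size at most $\ell$ has a copy in $X$ on which $\chi(e)=\hat\chi(\text{type of }e)$.
\end{lemma}

\begin{proof}
Let $r$ be the Ramsey number for a homogeneous $\ell$-set when $k$-sets are colored by functions from types to $\{0,1\}$. It is a tower of bounded height in $M$. Put $\eps=1/(4r^kM^{2^k})$, and take $L$ from Lemma~\ref{l:main} for $h=1$ and size $1/\eps$. Let $X$ consist of $r$ consecutive intervals of length $n$, colored uniformly at random. The intervals carry a complex $\bc$, in which an edge is colored by its type.

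For $|J|=j$, the proper subfaces have at most $L^{2^kn^{j-1}}$ colorings with $L$ colors, each with at most $L^{2^k}$ frames. There are $n^j$ independent colors on $\Omega_J$. If $n=L^{O_k(1)}$ is large, the Chernoff bound and a union bound give a coloring of $X$ in which the color on $\Omega_J$ has conditional entropy at least $\log M-(c_0\eps)^2$ given any such frame, and each type has density at least $M^{-2^k}/2$ in each $\Omega_I$. In particular, $\bc$ is $(\eps,L)$-stable.

Apply Lemma~\ref{l:main} with $G^+=(\text{type},\chi)$. By (a), for every $I$ and every type $\tau$, some pair $(\tau,\chi_I(\tau))$ is allowed on the frame of $\tau$. Choose $\ell$ intervals on which $\chi_I$ is a fixed function $\hat\chi$. Place any $M$-colored set of size $\ell$ on these intervals, color its edges by $(\tau,\hat\chi(\tau))$, and make all other edges invisible. The template colors this graph, so (b) gives the required copy. Smaller sets extend to sets of size $\ell$.
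\end{proof}

\section{Body Part of the Proof of the Upper Bounds}

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:partite}]
Choose $C_1$ so that $f(M)=E^{\circ C_1}(M)$ exceeds the number $L$ of Lemma~\ref{l:main} for $h=E(M)$. Take $\bc$ and $M$ from Lemma~\ref{l:stable}, and apply Lemma~\ref{l:main} with $G^+=G$. For large $C$ we have $h,L\le N$.

If $T$ colors a member of $\cF$, it colors an $h$-vertex member, and (b) gives (ii). Otherwise, recolor each edge $e$ with $G(e)\notin g_I(\partial\bc(e))$ by a color from that set. By (a), the resulting $G'$ is within $\eps$ of $G$. Any copy of $F$ in $G'$ would pull $\bc$ back to a coloring of $F$ by $T$, so (i) holds. Theorem~\ref{t:partite} follows from \eqref{e:ack}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ordinary}(a)]
Let the members of the finite family have at most $\ell\ge k$ vertices. Let $\cP$ be the property of having none of them as an induced subgraph, and let $r$ and $\cF$ be as in Corollary~\ref{c:test}. We bound $\Psi_\cF(M)$ for $M\ge r$.

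Fix a template $T$ of size at most $M$. Using fixed surjections, decode any $(rM)$-colored set as follows. The color of a vertex gives a part $i$ and an element of $C_{\{i\}}$. The color of a crossing face with $2\le|J|<k$ gives an element of $C_J$. The color of a crossing $k$-set gives an element of $g_I(\text{frame})$. The decoded graphs are exactly the graphs without invisible edges that $T$ colors.

Take $X$ from Lemma~\ref{l:ramsey} with $rM$ colors, and suppose that its decoding has a completion $\chi\in\cP$. Applying $\hat\chi$ to any $(rM)$-colored set gives a completion of its decoding. This completion lies in $\cP$, since each of its subgraphs on at most $\ell$ vertices occurs in $\chi$. So if $T$ colors any member of $\cF$, then the decoding of $X$ is one. Hence $\Psi_\cF(M)\le A_1^{\circ O_{k,\ell}(1)}(M)$, and $N\le A_k(O(1/\eps))$ by \eqref{e:ack}.

For $n\ge2r^2N^3$, apply \eqref{e:test} and take a union bound over the members of the family and their at most $(rN)^\ell$ positions. Some member $F_0$ has at least $n^{v(F_0)}/N^{O(1)}$ induced copies. For smaller $n$, one copy suffices.
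\end{proof}

\begin{proof}[Proof of Corollary \ref{c:fox}]
If $n^k<1/\eps$, one copy suffices. Otherwise there are $\Omega(\eps n^k)$ edge-disjoint copies of $F$. In some equipartition indexed by $V(F)$, a constant proportion of them have each vertex in its own part. Keep $\Theta(\eps n^k)$ of these, and let $G$ be their union. Then $H(G)=O(\eps\log(1/\eps))$, and $G$ is at distance $\Omega(\eps)$ from every $F$-free partite graph. Apply Theorem~\ref{t:main} to $F$, with its non-edges invisible, and use \eqref{e:ack}.
\end{proof}

\section{Lemmas for the Lower Bound and Their Proofs}

\begin{df}[Programs]
A \emph{program} consists of finitely many relation symbols and finitely many \emph{rules}
\[
R_1(\vec x_1)\wedge\dots\wedge R_p(\vec x_p)\to R_0(\vec x_0).
\]
The variables inside an atom are distinct, but they may take equal values. The program is \emph{simple} if no two atoms of a rule have the same set of variables. A \emph{model} is a choice of relations on a set satisfying every instance of every rule. Its \emph{facts} are the atomic statements that hold in it. We allow $\exists$ and $\vee$ in premises as abbreviations. Each occurrence of a quantifier introduces a new variable, and a disjunction splits a rule into several.
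\end{df}

\begin{prop}\label{p:program}
For each $k\ge2$ there are $c>0$ and a simple program with $k$-ary symbols, one of them called $\Alarm$, with the following property. For all small $\eps$ it has a model $\mathfrak M$ on a finite set $V$ such that:
\begin{enumerate}
\item[(a)] $\Alarm$ has density at most $1/A_k(c/\eps)$ in $V^k$;
\item[(b)] if $V'\subset V$, and $\cE\subset V^k$ has density at most $\eps$ and contains $V^k\setminus(V')^k$, then $\Alarm$ is nonempty in every model on $V'$ that contains all facts of $\mathfrak M$ on tuples outside $\cE$.
\end{enumerate}
\end{prop}

Each vertex will carry names of rapidly growing lengths. A model that recognizes equal names at one level will be forced to recognize them at the next, by comparing two codewords position by position. A vertex devoted to one position could be deleted cheaply. We therefore encode a position as an inner product of data held by two vertices.

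We begin with a Tanner code \cite{Tan,SS}. We use the theorem of Kassabov, Lubotzky and Nikolov \cite{KLN} that the groups $\mathrm{SL}_m(\FF_2)$, $m\ge3$, have generating sets of bounded size whose Cayley graphs have spectral gap bounded away from zero.

\begin{lemma}[The code]\label{l:code}
There are an absolute constant $\Delta$, an involution $i\mapsto\bar\imath$ of $[\Delta]$, and a linear code $C_0\subset\FF_2^\Delta$ of distance greater than $\Delta/100$, with the following property. Every field $\FF$ of order $q=2^m\ge8$ has invertible $\FF_2$-linear maps $L_1,\dots,L_\Delta$ such that:
\begin{enumerate}
\item[(a)] at least $2^{q-1}$ \emph{words} $\sigma:\FF^\times\to C_0$ satisfy $\sigma(d)_i=\sigma(L_id)_{\bar\imath}$ for all $d,i$;
\item[(b)] every nonempty $S\subset\FF^\times$ with $|S|<(q-1)/200$ contains some $d$ with $L_id\in S$ for at most $\Delta/100$ indices $i$.
\end{enumerate}
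\end{lemma}

\begin{proof}
List the generators, their inverses and equally many identities, padding to a fixed length. Let the $L_i$ be all products of a fixed large number of entries, so that $L_{\bar\imath}=L_i^{-1}$ for a fixed involution. The walk on the group then has nontrivial eigenvalues at most $1/200$, and so does the induced walk on $\FF^\times$. Thus at most $\Delta|S|(|S|/(q-1)+1/200)$ pairs $(d,i)$ have $d,L_id\in S$. This gives (b).

The Gilbert--Varshamov bound gives $C_0$ of codimension at most $\Delta/4$. The identifications in (a) leave at least $(q-1)\Delta/2$ free bits, and membership in $C_0$ imposes at most $(q-1)\Delta/4$ equations. This gives (a).
\end{proof}

\begin{sett}[Levels, addresses and names]\label{set:levels}
Let $q=2^m$ be large. The \emph{levels} are $*,0,1,\dots,J$. Put $m_*=m_0=m$ and $m_{j+1}=2^{m_j}-1$. Define
\[
\varphi_2(j)=j+1,\quad \varphi_{a+1}(j)=\varphi_a^{\circ m_j}(j),\quad j_i=\varphi_k^{\circ i}(0),\quad J=j_{q-1}.
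\]
The levels $j_0,\dots,j_{q-2}$ are called \emph{outer}. Let $\FF^{(j)}$ be the field of order $q_j=2^{m_j}$. By induction, $m_j>A_2(j)$, and $\varphi_a\ge A_{a-1}$ for $a\ge3$. Therefore
\begin{equation}\label{e:growth}
q_J\ge A_k(q-2).
\end{equation}
In each field fix a multiplicative generator $\gamma$. The elements $e_s=\gamma^{s-1}$, $1\le s\le m_j$, form a basis over $\FF_2$.

A vertex has one \emph{block} $(\beta_1,\dots,\beta_{73})\in X_j=(\FF^{(j)})^{73}$ for each level. Thus $V=X_*\times\prod_jX_j$, with uniform measure $\mu$. The \emph{seed} of a block is $(\beta_1,\dots,\beta_{12})$, and its \emph{pointer} is $(\beta_{13},\dots,\beta_{24})$. The \emph{address} $D_j(x,z)$ is the inner product of the level-$j$ seed of $x$ and the level-$j$ pointer of $z$. The \emph{address relations} are
\begin{gather*}
d=1,\quad d=e_{m_j},\quad d=\gamma^{-1},\quad d=d',\quad d=\gamma d',\quad d=L_id',\\
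d=d'+d'',\quad (d+1)d'=1,\quad d\in\{e_1,\dots,e_{m_j}\}.
\end{gather*}
Each is the zero set of a map $(\FF^{(j)})^3\to\FF^{(j)}$ of degree at most $2$ over $\FF_2$. For the last one, write $d=\sum d_se_s$ and use the coordinates $1+\sum_sd_s$ and $d_s\sum_{s'<s}d_{s'}$ for $s\ge2$. In terms of three seeds and three pointers, each relation therefore reads $Q=0$, where $Q:(\FF^{(j)})^{72}\to\FF^{(j)}$ has degree at most $4$ over $\FF_2$.

Consider the following functions $\pi$ of a block: all nonempty sums of the $\beta_i$, and $Q(\beta_1,\dots,\beta_{72})+\beta_{73}$ for each of these maps $Q$. The list is indexed in the same way at every level, and its length is an absolute constant. A \emph{port} is a pair $u=(x,\pi)$. Its \emph{level-$j$ name} is the value of $\pi$ on block $j$ of $x$. Each $\pi$ is uniformly distributed. A symbol with ports as arguments stands for a finite family of symbols on vertices, indexed by the functions $\pi$. Addresses of ports are those of their vertices.
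\end{sett}

\begin{lemma}[Certification]\label{l:cert}
For each address relation there is a formula, built with $\wedge$ and $\exists$ from a binary predicate $\In$ on ports and independent of the level and of $q$, such that the following hold at every level $j$.
\begin{enumerate}
\item[(a)] If $\In$ implies equality of level-$j$ names, the formula implies the relation.
\item[(b)] For each $Y\subset X_j$ of sufficiently small measure $y$ there is $Z\subset X_j$ of measure $O(y)$ with this property. Suppose that $U\subset V$ attains every block in $X_j\setminus Y$, and that $\In$ holds for all pairs of ports of $U$ with equal names. Then the formula holds whenever the relation holds among vertices of $U$ whose blocks are outside $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a name $\alpha$ \emph{good} if $\Prob[Y\mid\beta_1+\beta_2=\alpha]\le1/200$. At most a fraction $200y$ of the names are not good. Let $Z$ consist of the blocks in which one of $\beta_1,\dots,\beta_{24}$ is not good.

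We first certify that the names $\alpha_1,\dots,\alpha_g$ of $g\le62$ ports sum to zero. Ask for vertices $w,w',w_1,\dots,w_g$ with
\[
(\beta_1+\beta_2)(w_i)=\alpha_i,\qquad \beta_1(w_i)=\beta_i(w),\qquad \beta_2(w_i)=\beta_i(w'),
\]
and $(\beta_1+\dots+\beta_g)(w)=(\beta_1+\dots+\beta_g)(w')$, each equality being expressed by $\In$. These equalities imply $\sum\alpha_i=0$. Conversely, suppose that the $\alpha_i$ are good and sum to zero, and choose the blocks at random subject to the equalities. The blocks of $w$ and $w'$ are uniform, and that of $w_i$ is uniform given $\beta_1+\beta_2=\alpha_i$. All avoid $Y$ with probability at least $1-2y-62/200>0$. So witnesses exist in $U$.

Now let $\xi$ be the vector of $72$ seed and pointer coordinates for which $Q(\xi)=0$ is to be certified. Ask for vertices $w_S$, $\emptyset\ne S\subset[5]$, whose first $72$ coordinates $\xi_S$ satisfy
\[
\xi_S=\xi+\sum_{i\in S}(\xi_{\{i\}}+\xi),\qquad
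\sum_S\bigl(Q(\xi_S)+\beta_{73}(w_S)\bigr)+\sum_S\beta_{73}(w_S)=0.
\]
These are boundedly many conditions of the kind just certified. Fifth differences of $Q$ vanish, so the first equations give $Q(\xi)=\sum_SQ(\xi_S)$. This proves (a). For (b), choose the $\xi_{\{i\}}$ and the last coordinates uniformly. Each of the $31$ blocks is then uniform. With probability $1-O(y)$ they all avoid $Y$ and all names involved are good.
\end{proof}

From now on, an address relation inside a rule stands for its formula. We say that level $j$ is \emph{certified on $U'$ from $U$} if all true address relations among vertices of $U'$ satisfy their formulas whenever $\In$ holds for all equal-named pairs of ports of $U$.

For outer $j$ put $\bar D_j=(D_*,D_j)$, with values in $\bar\FF_j=\FF^{(*)}\times\FF^{(j)}$. For other $j$ put $\bar D_j=D_j$ and $\bar\FF_j=\FF^{(j)}$. The \emph{extended} seed and pointer are those on which $\bar D_j$ depends.

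\begin{lemma}[Cleaning]\label{l:clean}
There is an absolute $\eta_0>0$ such that, if $B\subset V$ has $\mu(B)\le\eta_0$ and $q\ge1/\eta_0$, there are nonempty sets
\[
V\setminus B\supset U_0\supset U_0^*\supset U_0^+\supset U_1\supset\dots\supset U_{J-1}^+\supset U_J
\]
with the following properties for $0\le j<J$.
\begin{enumerate}
\item[(C1)] Level $*$ is certified on $U_0$ from $V\setminus B$, and level $j$ is certified on $U_j^*$ from $U_j$.
\item[(C2)] For $x\in U_j^+$ and $d\in\bar\FF_j$ we have $\mu\{z\in U_j^*:\bar D_j(x,z)=d\}\ge1/(2|\bar\FF_j|)$.
\item[(C3)] Let $K_0\ne\emptyset$ be the set of ports of $U_{j+1}$ with a given level-$(j+1)$ name. There are nonempty sets $K_1,K_2,K_3$ of ports of $U_j^+$ with that name such that the following holds whenever $(i,l,n)$ is $(0,1,2)$, $(0,2,1)$ or a permutation of $(1,2,3)$. For all $u\in K_i$, $v\in K_l$ and $d\in\bar\FF_j$, some $p\in K_n$ has $\bar D_j(u,p)=\bar D_j(v,p)=d$.
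\end{enumerate}
\end{lemma}

\begin{proof}
\step{Bad blocks} Let $Y_j$ be the set of blocks $\omega\in X_j$ with $\mu(B\mid\omega)\ge1/4$. The functions $\mu(B\mid\text{block }j)-\mu(B)$ are orthogonal projections of $1_B$ onto mutually orthogonal spaces. Hence $\sum_j\mu(Y_j)\le64\mu(B)$, where the sum includes $*$. Let $Z_j$ be given by Lemma~\ref{l:cert} for $Y_j$.

\step{Sampling} Let $f$ be a $[0,1]$-valued function of the extended pointer $P$. For extended seeds $c,c'$ put
\[
\mathrm{dev}_f(c,c')=\max_{d,d'}\Bigl|\,|\bar\FF_j|^2\,\Ex_Pf(P)1[\langle c,P\rangle=d,\ \langle c',P\rangle=d']-\Ex f\Bigr|.
\]
We claim that $\Ex_{c,c'}\mathrm{dev}_f\le\xi_j$, where $\xi_j=2q^{-2}$ for outer $j$ and $\xi_j=q_j^{-4}$ otherwise. Expanding the indicator in characters gives
\[
\mathrm{dev}_f(c,c')\le\sum_{(\lambda,\lambda')\ne0}|\hat f(\lambda c+\lambda'c')|,\qquad \lambda,\lambda'\in\bar\FF_j.
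\]
If $(\lambda,\lambda')$ has a nonzero level-$j$ component, each frequency occurs with probability at most $q_j^{-12}$. By Parseval's identity that term has mean at most $q_j^{-6}$. For outer $j$ there are at most $q^2$ further terms, each with mean at most $q^{-6}$. Since $q_j\ge q$, the claim follows. Note that $\sum_j\xi_j=O(1/q)$.

\step{Construction} Each set will have the form $V\setminus(B\cup W)$, where for $U_j$, $U_j^*$ and $U_j^+$ the set $W$ depends only on the blocks $*,0,\dots,j$. The deletions below have total measure $O(\sum\mu(Y_j)+\sum\xi_j)=O(\eta_0)$, so $\mu(W)\le1/8$ throughout. We also maintain that $U_j$ attains every block outside $Y_j$.

Obtain $U_0$ from $V\setminus B$ by deleting the vertices with block $*$ in $Z_*$. Obtain $U_j^*$ from $U_j$ by deleting those with block $j$ in $Z_j$. This gives (C1).

Next let $f(P)=\mu(U_j^*\mid P)$, so that $\Ex f\ge3/4$. Delete the vertices whose extended seed $c$ has $\mathrm{dev}_f(c,c')>1/4$ for all $c'$. They have measure at most $4\xi_j$. Call the remaining set $U_j^+$. Summing over $d'$ gives (C2).

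Finally, for each name occurring in a block of $X_{j+1}\setminus Y_{j+1}$, fix such a block $\omega$ and a function $\pi$ with that value. Since $W$ is independent of block $j+1$, we have $\mu(U_j^+\mid\omega)\ge1/2$. Put $f_c(P)=\mu(U_j^+\mid\omega,c,P)$. At least a third of the extended seeds are \emph{rich}, meaning $\Ex f_c\ge1/4$. Say that $(c,c')$ \emph{covers} $c''$ if $\mathrm{dev}_{f_{c''}}(c,c')<1/4$.

Choose rich seeds $c_1,c_2,c_3$ independently at random. Each fails to be covered by the other two with probability at most $36\xi_j$. Call $c$ \emph{exceptional} for this name unless $(c,c_1)$ covers $c_2$ and $(c,c_2)$ covers $c_1$. The expected fraction of exceptional seeds is at most $24\xi_j$. Fix a choice for which all three seeds are covered and this fraction is at most $100\xi_j$. Let $K_l$ consist of the ports $(p,\pi)$, where $p\in U_j^+$ has block $\omega$ and extended seed $c_l$.

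Obtain $U_{j+1}$ from $U_j^+$ by deleting the vertices with block $j+1$ in $Y_{j+1}$, and those whose extended seed is exceptional for one of their names. The second deletion has measure $O(\xi_j)$ given any value of block $j+1$. So every block outside $Y_{j+1}$ is still attained, and (C3) holds by the definition of covering.
\end{proof}

Now fix $\eta=10^{-3}$, and let $q$ be the largest power of $2$ with $\eps q\le\eta_0\eta^{k-1}$. Given $V'$ and $\cE$ as in Proposition~\ref{p:program}, put $\cE_k=\cE$ and
\[
\cE_{a-1}=\bigl\{\vec x\in V^{a-1}:\mu\{z:(\vec x,z)\in\cE_a\}>\eta_a\bigr\},
\]
where $\eta_k=\eta/q$ and $\eta_a=\eta$ for $a<k$. A tuple outside $\cE_a$ has all its vertices in $V'$. Let $B$ be the set of $x$ such that $\cE$ has density greater than $\eta^{k-1}/q$ among the tuples starting with $x$. Then $\cE_1\subset B$, $V\setminus V'\subset B$ and $\mu(B)\le\eta_0$. Take the sets of Lemma~\ref{l:clean} for this $B$.

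\begin{df}[Gadgets]
A \emph{gadget of order $a$} consists of \emph{work symbols} of arity between $2$ and $a$, finitely many rules, and a positive existential formula $\Link(u,v)$ on ports. Conclusions are work atoms. Premises may also use $\In$ and a binary predicate $\Act$, while $\Link$ uses only work symbols and $\Act$. By convention, every work atom $R(x_1,\dots,x_p)$, including a conclusion, is accompanied by the condition $\Act(x_1,x_p)$.

A gadget of order $k$ is used only at an outer level $j=j_{i-1}$, and there a tuple is called \emph{active} if $D_*(x_1,x_p)=\gamma^{i-1}$. For order $a<k$ all tuples are active.
\end{df}

\begin{lemma}[Gadgets]\label{l:gadget}
For $2\le a\le k$ there is a gadget $\Gamma_a$, independent of $\eps$, such that the following hold at every level $j\ge0$ with $j'=\varphi_a(j)\le J$, which must be outer if $a=k$.
\begin{enumerate}
\item[(S)] There are \emph{true} work relations on $V$, independent of $\cE$ and $V'$, that satisfy the rules whenever $\In$ implies equality of level-$j$ names. For them, $\Link$ implies equality of level-$j'$ names.
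\item[(C)] Let relations on $V'$ be given such that:
\begin{itemize}
\item $\In$ holds for all pairs of ports of $U_j$ with equal level-$j$ names, and $\Act$ holds for all active pairs in $U_j$;
\item every rule instance whose conclusion starts in $U_j^+$ is satisfied;
\item every true work fact of arity $a$ is present if its tuple is active, starts in $U_j^+$ and lies outside $\cE_a$.
\end{itemize}
Then $\Link$ holds for all pairs of ports of $U_{j'}$ with equal level-$j'$ names.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $D=D_j$. In proving (C), all addresses are taken between vertices of $U_j^*$, so their relations are certified by (C1). For $x\in U_j^+$, (C2) shows that every $d$ equals $D(x,z)$ for some $z\in U_j^*$ with $(x,z)$ active. Comparing (C2) with the definition of $\cE_{a-1}$ gives more:
\begin{itemize}
\item[$(\dagger)$] If $\vec x\notin\cE_{a-1}$ starts at $x_1\in U_j^+$, then for all but $2\eta q_j$ addresses $d$ there is $z\in U_j^*$ with $D(x_1,z)=d$ such that $(\vec x,z)$ is active and outside $\cE_a$.
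\end{itemize}

\step{Order $2$} By Lemma~\ref{l:code}(a), we can encode level-$(j+1)$ names injectively as words over level $j$. Let $\sigma_u$ be the word of the port $u$. The work symbols and their true meanings are:
\begin{itemize}
\item $\Mem_\tau(u,z)$, for $\tau\in C_0$: $D(u,z)\ne0$ and $\sigma_u(D(u,z))=\tau$;
\item $T(u,v)$: $D(u,v)=\gamma^s$ with $0\le s\le q_j-2$, and $\sigma_u,\sigma_v$ agree at $\gamma^0,\dots,\gamma^s$;
\item $O(u,v)$: $\sigma_u=\sigma_v$.
\end{itemize}
For every $I\subset[\Delta]$ with $|I|\ge0.99\Delta$, and all $\tau,\tau^i\in C_0$ with $(\tau^i)_{\bar\imath}=\tau_i$ for $i\in I$, include the rule
\[
\bigwedge_{i\in I}\bigl(\Mem_{\tau^i}(u,z_i)\wedge D(u,z_i)=L_iD(u,z)\bigr)\to\Mem_\tau(u,z).\tag{A1}
\]
With $p,p',w$ ranging over ports, define
\begin{align*}
\mathrm{Agree}&=\textstyle\bigvee_\tau\exists z,z'\,[\Mem_\tau(u,z)\wedge\Mem_\tau(v,z')\wedge D(u,z)=D(v,z')=D(u,v)],\\
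\mathrm{Prev}&=\exists p\,[T(u,p)\wedge T(v,p)\wedge D(u,p)=D(v,p)\wedge D(u,v)=\gamma D(u,p)],\\
\Link&=\exists p,w,p'\,[O(u,p)\wedge O(w,p)\wedge O(w,p')\wedge O(v,p')].
\end{align*}
The remaining rules are
\begin{gather*}
\mathrm{Agree}\wedge D(u,v)=1\to T(u,v),\qquad \mathrm{Agree}\wedge\mathrm{Prev}\to T(u,v),\\
\mathrm{Agree}\wedge\mathrm{Prev}\wedge D(u,v)=\gamma^{-1}\to O(u,v).
\end{gather*}
The true relations satisfy (A1) because of the distance of $C_0$, and the other rules by their definitions. This proves (S).

For (C), fix a port $u$ of $U_j^+$. Call $d\ne0$ \emph{known} if $\Mem_{\sigma_u(d)}(u,z)$ is present for some $z\in U_j^*$ with $(u,z)$ active and $D(u,z)=d$. By $(\dagger)$, fewer than $(q_j-1)/200$ addresses are unknown. If any were unknown, Lemma~\ref{l:code}(b) and (A1) would make one of them known. So all are known.

Fix a name and its sets $K_0,\dots,K_3$ from (C3). Call $(u,v)\in K_i\times K_l$ \emph{admissible} if $(i,l,n)$ is one of the triples listed there for some $n$. For $p\in K_n$, the pairs $(u,p)$ and $(v,p)$ are then admissible too. We show by induction on $s$ that $T(u,v)$ holds for every active admissible pair with $D(u,v)=\gamma^s$. The formula $\mathrm{Agree}$ holds because all addresses are known. For $s>0$, (C3) gives $p$ such that $(u,p)$ and $(v,p)$ are active with address $\gamma^{s-1}$, so $\mathrm{Prev}$ holds. At $s=q_j-2$ we also obtain $O(u,v)$. Finally, for $u,v\in K_0$ take any $w\in K_1$. Two applications of (C3), at address $\gamma^{-1}$, give $p,p'\in K_2$ witnessing $\Link(u,v)$.

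\step{Order $a\ge3$} We store $m_j$ consecutive uses of $\Gamma_{a-1}$ in a Hadamard code. For $1\le s\le m_j$, let $R_s$ be the true relation of its work symbol $R$ at level $l_s=\varphi_{a-1}^{\circ(s-1)}(j)$. The work symbols of $\Gamma_a$ and their true meanings are:
\begin{itemize}
\item $R^t(\vec x,z)$, for $t\in\FF_2$: $\sum_sd_s1[R_s(\vec x)]=t$, where $D(x_1,z)=\sum_sd_se_s$;
\item a new symbol $O(u,v,z)$: $u$ and $v$ have equal level-$j'$ names.
\end{itemize}
Put $\Link(u,v)=\exists z\,O(u,v,z)$, and write $\Link'$ for the formula of $\Gamma_{a-1}$. To \emph{read} a formula or rule of $\Gamma_{a-1}$ \emph{at} $(h,h')$, delete its $\Act$ atoms, replace each work atom $R(\vec x)$ by $R^1(\vec x,z)$ with a new variable $z$, and add the condition $D(x_1,z)=D(h,h')$. The rules are as follows.
\begin{enumerate}
\item[(B1)] $R^t(\vec x,z)\wedge R^{t'}(\vec x,z')\wedge D(x_1,z'')=D(x_1,z)+D(x_1,z')\to R^{t+t'}(\vec x,z'')$.
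\item[(B2)] Each rule of $\Gamma_{a-1}$, read at $(h,h')$, with the extra premise $D(h,h')=1$.
\item[(B3)] Each rule of $\Gamma_{a-1}$, read at $(h,h')$, with its $\In$ atoms replaced by $\Link'$ read at $(g,g')$. The extra premises are that $D(h,h')$ and $D(g,g')$ are basis vectors and $D(h,h')=\gamma D(g,g')$.
\item[(B4)] $D(h,h')=e_{m_j}\wedge(\Link'(u,v)\text{ read at }(h,h'))\to O(u,v,z)$.
\end{enumerate}
At address $e_s$, the true relation $R^1$ is $R_s$. The extra premises of (B3) say that the two addresses are $e_s$ and $e_{s-1}$ for some $s\ge2$. So (S) follows from (S) for $\Gamma_{a-1}$.

For (C), define an $s$-th structure for $\Gamma_{a-1}$. In it, $R(\vec x)$ holds if $x_1\in U_j^+$ and $R^1(\vec x,z)$ is present for some $z\in U_j^*$ with $(x_1,z)$ active and $D(x_1,z)=e_s$. Its $\Act$ always holds. Its $\In$ is the given one for $s=1$, and is $\Link'$ of the previous structure for $s>1$. By (B2) and (B3), it satisfies every rule instance whose conclusion starts in $U_j^+$.

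Suppose that $R_s(\vec x)$ is true, has arity $a-1$, starts in $U_j^+$, and that $\vec x\notin\cE_{a-1}$. By $(\dagger)$, more than half of all addresses carry a true fact $R^t(\vec x,z)$ that is present. Two of these addresses sum to $e_s$. So (B1) puts $R(\vec x)$ into the $s$-th structure.

We can therefore apply (C) for $\Gamma_{a-1}$ at the levels $l_1,\dots,l_{m_j}$ in turn. Each application supplies the hypothesis on $\In$ for the next. The last one, together with (B4), gives the conclusion.
\end{proof}

\section{Body Part of the Proof of the Lower Bounds}

\begin{proof}[Proof of Proposition \ref{p:program}]
\step{The program} Use the work symbols of $\Gamma_k$, two binary symbols $I_*$ and $I_0$ on ports, and a binary symbol $\Alarm$. For $l\in\{*,0\}$ put
\[
\mathrm{Eq}_l(u,v)=\exists w\,[I_l(u,w)\wedge I_l(v,w)].
\]
Relations among the addresses $D_*$ are expressed by Lemma~\ref{l:cert}, with $\mathrm{Eq}_*$ as $\In$. Let $\Link_{g,g'}$ be $\Link$ with each $\Act(x,z)$ replaced by $D_*(x,z)=D_*(g,g')$. In each rule of $\Gamma_k$, replace $\Act(x,z)$ by $D_*(x,z)=D_*(h,h')$, and include two versions of the result.
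\begin{enumerate}
\item Replace $\In$ by $\mathrm{Eq}_0$, and add the premise $D_*(h,h')=1$.
\item Replace $\In$ by $\Link_{g,g'}$, and add the premises $D_*(h,h')=\gamma D_*(g,g')$ and $\exists f,f'\,[(D_*(h,h')+1)D_*(f,f')=1]$.
\end{enumerate}
The last premise says that $D_*(h,h')\ne1$. The final rule is
\[
D_*(g,g')=\gamma^{-1}\wedge\Link_{g,g'}\bigl((x,\beta_1),(y,\beta_1)\bigr)\to\Alarm(x,y).
\]
Pad all atoms to arity $k$ with new variables. The program is simple. Indeed, the work atoms in each rule of $\Gamma_k$ have different variable sets, and each $\In$ or $\Act$ has been replaced by atoms that contain new variables and have different variable sets.

\step{The model} The relations of $\mathfrak M$ ignore the padding. Let $I_l$ be equality of level-$l$ names, and let $\Alarm(x,y)$ say that $x$ and $y$ have the same $\beta_1$ at level $J$. On a tuple with $D_*(x_1,x_p)=\gamma^{i-1}$, where $1\le i\le q-1$, give each work symbol its true value for $\Gamma_k$ at level $j_{i-1}$. If $D_*(x_1,x_p)=0$, let all work facts hold. By Lemma~\ref{l:cert}(a) and (S), this is a model. Its $\Alarm$ has density $1/q_J$, so \eqref{e:growth} gives (a).

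\step{Robustness} Take a model on $V'$ as in (b). Say that an unpadded fact holds if one of its paddings does. The unpadded rules are then satisfied.

Let $u,v$ be ports of $V\setminus B$ with equal level-$l$ names, where $l\in\{*,0\}$. The vertices $w$ whose $\beta_1$ has that name form a set of measure $1/q$. By the definition of $B$, each of the facts $I_l(u,(w,\beta_1))$ and $I_l(v,(w,\beta_1))$ is missing on a part of this set of measure at most $\eta^{k-1}/q$. Hence $\mathrm{Eq}_l(u,v)$ holds.

By (C1), all true relations among the addresses $D_*$ on $U_0$ are now certified. By (C2), every value of $D_*$ occurs on $U_0$. For $i=1,\dots,q-1$ in turn, fix $(h,h')$ with $D_*(h,h')=\gamma^{i-1}$, take the previous such pair as $(g,g')$, and apply (C) at level $j_{i-1}$. We find that $\Link_{h,h'}$ holds for all pairs of ports of $U_{j_i}$ with equal level-$j_i$ names. The final rule gives $\Alarm(x,x)$ for each $x\in U_J$.
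\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
Give each $k$-set $I\subset[r]$ a symbol $R_I$ of the program and an ordering. A \emph{placement} of a rule is an injection of its variables into $[r]$ that sends each atom to a set with the right symbol and ordering. For large $r$ we can arrange that every symbol is used, and that each rule has a placement sending its conclusion to any prescribed $I$ with the right symbol. To see this, choose symbols and orderings at random. Since the program is simple, $\Omega(r)$ disjoint ways of placing the remaining variables give independent trials, each with a constant probability of success. A union bound over $I$ and the rules applies.

Let $G$ have $r$ copies of $V$ as its parts. A tuple of index $I$, taken in the order of $I$, is an edge if $R_I$ holds on it in $\mathfrak M$. Let $P_1,\dots,P_n$ be the $k$-graphs on $[r]$ that contain an edge $I$ with $R_I=\Alarm$, or contain the premises of a placed rule but not its conclusion. Since $\mathfrak M$ is a model, a random transversal of $G$ spans some $P_i$ with probability at most $\binom rk/A_k(c/\eps)$.

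Now restrict all parts to $V'\subset V$, and let $G'$ be a modification on these vertices. Let $\cE$ consist of the tuples that leave $V'$ or are changed at some index $I$. We claim:
\begin{itemize}
\item[$(\ddagger)$] If $\cE$ has density at most $\eps$, some transversal of $G'$ spans some $P_i$.
\end{itemize}
Suppose not. Declare that $R(\vec x)$ holds if $\vec x$ is an edge of $G'$ at every $I$ with $R_I=R$. By the property of placements, this is a model on $V'$. It contains all facts of $\mathfrak M$ outside $\cE$, and its $\Alarm$ is empty. This contradicts Proposition~\ref{p:program}. Taking $V'=V$ in $(\ddagger)$ and rescaling $\eps$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ordinary}(b)]
Keep $G$ and $P_1,\dots,P_n$ from the previous proof.

\step{The family} A vertex is \emph{joined} to a clique if it forms an edge with every $k-1$ of its vertices. Put $s=n(1+nr)+r+k$. Let $F$ consist of a vertex $o$, vertices $v_{i,a}$, and disjoint cliques $Q^1_{i,a},Q^2_{i,a}$, for $i\in[n]$ and $a\in[r]$. The orders of the $2nr$ cliques are distinct multiples of $10s$. Join $o$ to every clique, join $v_{i,a}$ to $Q^1_{i,a}$ and $Q^2_{i,a}$, and put $P_i$ on $S_i=\{v_{i,1},\dots,v_{i,r}\}$. There are no other edges.

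Let $\cF_k$ consist of the $k$-graphs that agree with $F$, except possibly on $k$-sets having at least two vertices in some $S_i$ and a vertex outside that $S_i$. For $k=2$ there are no such sets, so $\cF_2=\{F\}$.

\step{The host} Take $G$ and, for each $i$, a disjoint copy of $F-S_i$, called \emph{region $i$}. Join every vertex in part $a$ of $G$ to the cliques $Q^1_{i,a}$ and $Q^2_{i,a}$ of region $i$, for all $i$. Replace each vertex of $G$ by a class of $t$ twins and each vertex of a region by a class of $t|V|$ twins, where $t$ is arbitrary. No edge has two vertices in one class. Call the blow-up of one of the cliques $Q$ a \emph{cluster}.

\step{Few copies} Consider an induced copy of a member of $\cF_k$. No edge meets two clusters, and a clique has at most one vertex in each class and in each part of $G$. So each $Q$ has all but fewer than $s$ of its vertices in one cluster, which therefore has at least $|Q|$ classes. Two of the cliques cannot use the same cluster, since there would be an edge between them.

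Thus the image of $o$ is joined to $2nr$ clusters. A vertex of $G$ is joined to only $2n$ clusters, and a region vertex other than a copy of $o$ is joined to at most two. Hence all these clusters lie in one region $i$. Comparing orders, each $Q$ lies in its own cluster. The image of $v_{i,a}$ is joined to exactly two clusters of region $i$, namely those of $Q^1_{i,a}$ and $Q^2_{i,a}$. So it lies in part $a$ of $G$.

Every copy therefore contains a transversal of $G$ spanning some $P_i$. The induced density of each member of $\cF_k$ is $O(1/A_k(c/\eps))$.

\step{Large distance} Change a fraction $\eps'$ of the $k$-sets, and choose a random vertex from each class. The following three quantities have expectation $O(\eps')$:
\begin{itemize}
\item the number of changed $k$-sets among the chosen region vertices;
\item the fraction of $x\in V$ for which one of the $r$ chosen copies of $x$ forms a changed $k$-set with $k-1$ chosen region vertices;
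\item the fraction of changed tuples in the chosen copy of $G$.
\end{itemize}
For small $\eps'$, fix a choice for which the first quantity is zero and the others are $O(\eps')$. Remove the vertices counted by the second quantity to obtain $V'$. If $\eps'$ is a small constant multiple of $\eps$, then $(\ddagger)$ gives a transversal spanning some $P_i$. Together with the chosen vertices of region $i$, it spans a member of $\cF_k$. So the host is $\Omega(\eps)$-far from being induced $\cF_k$-free. Rescaling $\eps$ completes the proof.
\end{proof}

\end{document}
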